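\documentclass{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage{titlesec}
\usepackage[hidelinks]{hyperref}
\titleformat*{\section}{\centering\large\scshape}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{3pt}{}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{rke}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem*{ththm}{Theorem}
\newtheorem*{thpb}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Or}{\mathcal{O}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Balls, Boxes and Polynomial Congruences\\ in a Fixed Number of Variables}
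\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a system of polynomial congruences modulo $p^k$, in a fixed number of variables, can be solved in randomised time polynomial in its degree, its number of equations, $k$ and $\log p$. Its solutions can be counted in deterministic polynomial time if $\log p$ is replaced by $p$. It follows that solvability in $\Z_p$ is decidable in randomised polynomial time in fixed dimension. The proofs take the description of valuations by Galois stable balls around the roots of a polynomial and make it vary in families.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Deciding whether polynomial equations have a common solution is NP-hard when the number $n$ of variables is free. When $n$ is fixed one hopes for polynomial time. Collins achieved this over the reals by cylindrical algebraic decomposition \cite{Col}, and Huang and Wong achieved it, with randomisation, over prime fields \cite{HW}. Over $\Z/p^k\Z$, Hensel's lemma takes care of the solutions that are smooth modulo $p$. A singular solution, however, may have exponentially many lifts modulo $p^j$, of which few or none lift further.

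In one variable the difficulty has been overcome: the roots can be found and counted in polynomial time \cite{BLQ}, \cite{KRRZ}, \cite{DS}. In several variables, the polynomial bounds that we know of restrict $k$, the degree, or the shape of the equations:

\begin{itemize}[noitemsep]
\item[--] Chakrabarti, Dwivedi and Saxena find a solution of a system in randomised polynomial time when $n+k$ is constant \cite{CDS}.
\item[--] Chakrabarti and Saxena describe the roots of a polynomial in two variables, in time polynomial in $p+k$ when the degree is constant \cite{CS}.
\item[--] Robelle, Rojas and Zhu count points on curves with separated variables \cite{RRZ}.
\end{itemize}

General decision procedures for $\Q_p$ go back to Cohen \cite{Coh}, Denef \cite{De} and Egidi \cite{Eg}, but to our knowledge none of them has been shown to run in polynomial time in fixed dimension. This leaves the following question.

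\begin{thpb}
Fix $n$. Given a prime $p$, an integer $k\ge1$ and polynomials $f_1,\ldots,f_s\in\Z[x_1,\ldots,x_n]$ of degree at most $d$, with coefficients reduced modulo $p^k$, can the system
\begin{equation}\label{sys}
f_1\equiv\ldots\equiv f_s\equiv0\pmod{p^k}\tag{S}
\end{equation}
be solved in time polynomial in $d$, $s$, $k$ and $\log p$?
\end{thpb}

Already for one equation in two variables, an efficient description of the solutions is asked for by Dwivedi, Mittal and Saxena at the end of \cite{DMS}.

\medskip

Our starting point comes from valuation theory. Building on Novacoski \cite{Nov} and R\"uth \cite{Ru}, Bengu\c s-Lasnier \cite{BL} reads the distances from a point to the roots of a polynomial $P$ on the Newton polygon of its Taylor expansion. He then describes a set $\{v(P)\ge\gamma\}$, called a diskoid, as a union of balls around the roots, and uses the Galois action on these balls to return to the base field. We apply this to the last variable of \eqref{sys}, with the other variables as parameters. On a suitable box of parameters the roots move analytically. Averaging their motion over each Galois stable ball gives an isometry of $\Z_p$ that identifies the fibres with one another, so that one fibre per box is enough. Polynomially many boxes suffice, and we obtain a positive answer.

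\begin{ththm}
Fix $n$.
\begin{enumerate}
\item There is a randomised algorithm, running in expected time polynomial in $d$, $s$, $k$ and $\log p$, which outputs either a solution of \eqref{sys} or ``none''. If a solution exists, it finds one with probability at least $1/2$.
\item The number of solutions of \eqref{sys} can be computed in deterministic time polynomial in $d$, $s$, $k$ and $p$. Within the same bound one can decide any prenex sentence over $\Z/p^k\Z$ in the variables $x_1,\ldots,x_n$ whose atoms are the congruences $f_\nu\equiv0$.
\end{enumerate}
\end{ththm}

The exponents are $2^{O(n)}$, as for Collins's algorithm. Replacing $p$ by $\log p$ in the second part would require counting points on plane curves of arbitrary degree over $\F_p$ in time polynomial in the degree and $\log p$, which is a well known open problem. We deduce from the first part that solvability in $\Z_p$ can be decided in randomised polynomial time for fixed $n$ (Corollary \ref{hilbert}), and that a factor of fixed degree of a polynomial modulo $p^k$ can be found for arbitrary $k$ (Corollary \ref{factor}).

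Several ingredients are borrowed. Projecting by discriminants and lifting sample points is Collins's scheme. The convergence of the roots is a theorem of Dwork and Robba \cite{DR}, which we reprove in the form we need. Boxes that extend analytically beyond their support are modelled on the complex cells of Binyamini and Novikov \cite{BN}; see also \cite{CCL}. Isometric trivialisations appear in Halupczok's work \cite{Ha}, and the use of averages and of roots of derivatives as centres goes back to Ax \cite{Ax} and Cohen. The diagram below shows how the pieces fit together.

\begin{center}
\begin{tikzcd}[column sep=9em,row sep=3em]
\left\{\begin{array}{c}\text{Newton polygons of}\\ \text{Taylor expansions}\end{array}\right\}
\ar[r,leftrightarrow,"\text{Novacoski}","\text{Bengu\c s-Lasnier}"']&
\left\{\begin{array}{c}\text{Balls around the roots}\\ \text{in one fibre}\end{array}\right\}
\ar[d,"\text{Dwork--Robba, averaging}"]\\
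\left\{\begin{array}{c}\text{Weighted sample}\\ \text{points in }\Z^n\end{array}\right\}&
\left\{\begin{array}{c}\text{Boxes in }\Z_p^n\end{array}\right\}\ar[l,"\text{centres and measures}"']
\end{tikzcd}
\end{center}

What we add is the passage from one fibre to a box at a cost of only $O(\log_p d)$ digits per variable. It is this bound that makes the number of boxes polynomial in the degree.

\medskip

The last section deals with primes so large that their residues cannot be listed. There we choose the balls at random. Through a given solution we draw an algebraic curve of small degree made of solutions, and Weil's bound shows that a random choice succeeds often enough.

\section{Preliminaries}

We write $v$ for the valuation of $\C_p$ with $v(p)=1$, and $B(a,r)$ for the ball $\{y;\ v(y-a)\ge r\}$. Measures are Haar measures, with $\Z_p^i$ of measure $1$. The Hasse--Schmidt derivatives $\partial_I$ are defined by $g(t+u)=\sum_I\partial_Ig(t)u^I$.

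\subsection{Polydiscs.}

For a tuple $t=(t_1,\ldots,t_q)$ put $v(t)=\min_l v(t_l)$. For a real number $M$ we consider the open polydisc
\[\D(M)=\{t\in\C_p^q;\ v(t)>-M\}.\]
It grows with $M$, and it contains $\Z_p^q$ when $M>0$.

\begin{lm}\label{schwarz}
Let $C$ be a complete algebraically closed valued extension of $\Q_p$. Suppose that $g=\sum g_It^I\in C[[t]]$ converges and has no zero on $\{t\in C^q;\ v(t)>\rho\}$. Then $v(g_I)+|I|\rho\ge v(g_0)$ for all $I$. In particular, on this polydisc,
\[v(g(t)-g(0))\ge v(g(0))+v(t)-\rho\quad\text{and}\quad v(g(t))=v(g(0)).\]
\end{lm}

\begin{proof}
Take a rational $\rho'>\rho$. Having no zero, $g$ is a unit of the Tate algebra of the closed polydisc $v(t)\ge\rho'$. Its constant term is therefore dominant \cite[\S5.1.3]{BGR}, that is, $v(g_I)+|I|\rho'>v(g_0)$ for $I\ne0$. Let $\rho'$ tend to $\rho$.
\end{proof}

\subsection{Algorithms.}

Polynomials are written densely and time is counted in bit operations. We use two standard facts \cite[Ch.~6 and 14]{GG}. In a fixed number of variables, resultants and squarefree parts of integer polynomials can be computed in polynomial time. The roots in $\F_p$ of a polynomial can be found in expected time polynomial in its degree and $\log p$.

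\section{Root Configurations and Whitney Balls}

In this section $P\in\Q_p[Y]$ has degree $m\ge1$ and satisfies $P(0)=0$.

\subsection{The $\delta$ invariant.}

\begin{defn}
For $y\in\Z_p$ we set
\[\delta(y)=\delta_P(y)=\max\{v(y-\alpha);\ P(\alpha)=0\}\in\Q\cup\{\infty\}.\]
As in \cite{BL}, the roots that attain the maximum are called \emph{optimising} for $y$.
\end{defn}

Since $0$ is a root, $\delta(y)\ge0$. The optimising roots are the roots lying in $B(y,\delta(y))$. This ball is stable under the absolute Galois group of $\Q_p$, so the group permutes them. By the ultrametric inequality,
\begin{equation}\label{stable}
v(y'-y)>\delta(y)\implies v(y'-\alpha)=v(y-\alpha)\ \text{ for every root }\alpha.
\end{equation}
The numbers $v(y-\alpha)$ are the slopes of the Newton polygon of $P(y+T)$. In particular (\cite{Nov}, \cite[Section 3]{BL}), if $P(y)\ne0$ then
\begin{equation}\label{eps}
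\delta(y)=\max_{i\ge1}\frac{v(P(y))-v(\partial_iP(y))}{i},
\end{equation}
which allows us to compute $\delta$ without knowing the roots.

\begin{defn}
Let $j\ge0$ be an integer. A coset $b+p^j\Z_p\subseteq\Z_p$ is a \emph{skeletal ball of level $j$} if $\delta(b)>j-1$. The condition does not depend on the representative $b$.
\end{defn}

\begin{lm}\label{skel}
There are at most $m$ skeletal balls of each level. If $P\in\Z[Y]$, those of level at most $R$ can be listed in time polynomial in $R$, $p$ and the size of $P$. They can also be listed in expected time polynomial in $R$, $\log p$ and the size of $P$.
\end{lm}

\begin{proof}
For each root $\alpha$, the set $\{y\in\Z_p;\ v(y-\alpha)>j-1\}$ is empty or a single coset of $p^j\Z_p$. This gives the bound.

The ball $\Z_p$ is skeletal of level $0$, and each skeletal ball of level $j+1$ lies in one of level $j$, say $b+p^j\Z_p$. The latter has $p$ children $b+p^ju+p^{j+1}\Z_p$, which can be tested by \eqref{eps}. Alternatively, divide $P(b+p^jU)$ by its content and reduce modulo $p$. The roots of the reduction are the residues of those $(\alpha-b)/p^j$ that are integral, so its roots $u\in\F_p$ give exactly the skeletal children.
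\end{proof}

\subsection{Whitney balls.}

Fix an integer $M\ge1$, the \emph{margin}.

\begin{defn}
The \emph{Whitney ball} of a point $y\in\Z_p$ with $P(y)\ne0$ is $y+p^r\Z_p$, where $r=\lceil\delta(y)\rceil+M$.
\end{defn}

By \eqref{stable}, $\delta$ is constant on a Whitney ball. These balls therefore form a partition of the complement of the roots in $\Z_p$.

\begin{prop}\label{whitney}
Let $R\ge0$ be an integer. There are at most $(R+1)mp^M$ Whitney balls on which $\delta\le R$. The complement of their union in $\Z_p$ has measure at most $mp^{-R-1}$.
\end{prop}

\begin{proof}
The Whitney balls with $\lceil\delta\rceil=j$ are the cosets of $p^{j+M}\Z_p$ that lie in a skeletal ball of level $j$ and in none of level $j+1$. The set where $\delta>R$ is the union of the skeletal balls of level $R+1$. Now apply Lemma \ref{skel}.
\end{proof}

\section{Balls in Families}\label{families}

We now let the polynomial depend on parameters $t=(t_1,\ldots,t_q)$. Throughout this section, $F\in\Q_p[[t]][Y]$ has degree $m\ge1$ in $Y$, and we assume:
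\begin{itemize}[noitemsep]
\item[(F1)] the coefficients of $F$ converge on $\D(M)$;
\item[(F2)] for every $t\in\D(M)$, the polynomial $F(t,Y)$ has $m$ distinct roots in $\C_p$.
\end{itemize}
We fix an integer $\lambda\ge0$ with $m<p^{\lambda+1}$. Every integer between $1$ and $m$ then has valuation at most $\lambda$.

By the formal implicit function theorem, each root of $F(0,Y)$ is the constant term of a unique series $\alpha\in\overline{\Q}_p[[t]]$ with $F(t,\alpha)=0$, and the coefficients of $\alpha$ lie in $\Q_p(\alpha(0))$. We call these $m$ series the \emph{formal roots}. By uniqueness, the Galois group permutes them as it permutes their constant terms.

\subsection{Convergence of the roots.}

The next statement is essentially the theorem of Dwork and Robba \cite{DR}. We include a proof because we need several variables and an explicit constant.

\begin{prop}\label{conv}
The formal roots converge on $\D(M-2\lambda)$.
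\end{prop}

\begin{proof}
By (F2), the leading coefficient and the discriminant of $F$ have no zero on $\D(M)$. They are thus units on every smaller closed polydisc. After dividing by the leading coefficient and rescaling $t$, it suffices to prove the following: if $F$ is monic over the Tate algebra $A=\C_p\langle t\rangle$ and its discriminant is a unit, then the formal roots converge for $v(t)>2\lambda$. We prove this first at the generic point of the polydisc, then at the origin.

Let $E$ be the completion of the fraction field of $A$ for the Gauss valuation, still written $v$. Consider the Taylor homomorphism
\[\tau(g)=g(t+u)=\sum_I\partial_Ig\,u^I .\]
For $0\ne g\in A$, the series $\tau(g)/g$ has constant term $1$ and integral coefficients. Such series form a group, so the same holds on the fraction field, and $\tau$ extends by continuity to $E$ with $v(\partial_Ig)\ge v(g)$. As we are in characteristic $0$, it extends uniquely to a homomorphism $\tau:\overline E\to\overline E[[u]]$ with $\tau(b)\equiv b \bmod (u)$. We keep the notation $\partial_Ib$ for the coefficients.

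Call a field $E\subseteq E'\subseteq\overline E$ \emph{$\rho$-convergent} if $\tau(b)$ converges for $v(u)>\rho$ whenever $b\in E'$. For $b\ne0$ we have $\tau(b)\tau(1/b)=1$, so in that case Lemma \ref{schwarz}, applied over the completion of $\overline E$, gives
\begin{equation}\label{cauchy}
v(\partial_Ib)\ge v(b)-\rho|I|\qquad(b\in E').
\end{equation}
We make two observations.
\begin{enumerate}
\item The maximal unramified extension $E^{ur}$ is $0$-convergent. Indeed, it is generated by integral elements $\beta$ whose minimal polynomial $Q$ has $v(Q'(\beta))=0$. The polynomial $\tau(Q)$ has coefficients in $\Or_E[[u]]$, so Newton's iteration shows that $\tau(\beta)$ has integral coefficients.
\item If $E'$ is $\rho$-convergent and $\beta^p=b\in E'^\times$, then $E'(\beta)$ is $(\rho+2)$-convergent. Indeed, $\tau(\beta)=\beta(1+g)^{1/p}$ with $g=\tau(b)/b-1$. On a closed polydisc $v(u)\ge\rho'>\rho+2$, the series $g$ has Gauss valuation at least $\rho'-\rho>2\ge p/(p-1)$, by \eqref{cauchy}. Hence the binomial series converges.
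\end{enumerate}
The value group of $E$ is $\Q$, so $E$ has no tame ramification and $\mathrm{Gal}(\overline E/E^{ur})$ is a pro-$p$ group \cite[\S5.3]{EP}. Moreover $E$ contains the $p$-th roots of unity. If $\beta\in\overline E$ is a root of $F$, then $E^{ur}(\beta)/E^{ur}$ is therefore a tower of Kummer extensions of degree $p$. Its degree is at most $m$, so the tower has at most $\lambda$ steps, and $E^{ur}(\beta)$ is $2\lambda$-convergent. By \eqref{cauchy} there is a real number $c$ such that
\[v(\partial_I\beta)\ge c-2\lambda|I|\quad\text{for all $I$ and all roots $\beta\in\overline E$ of $F$.}\]

We now pass to the origin. Let $A'=A[Y]/(F)$, in which $\partial F/\partial Y$ is invertible. The equation $F(t+u,Z)=0$ has a unique solution $Z=\sum Y_Iu^I\in A'[[u]]$ with $Y_0=Y$. Let $T^m+a_1T^{m-1}+\ldots+a_m\in A[T]$ be the characteristic polynomial of $Y_I$. Its roots in $\overline E$ are the $\partial_I\beta$, so $v(a_l)\ge l(c-2\lambda|I|)$, and the same bound holds for $v(a_l(0))$. After setting $t=0$, its roots are the coefficients of index $I$ of the $m$ formal roots. These coefficients thus have valuation at least $c-2\lambda|I|$, as required.
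\end{proof}

\subsection{Transporting the balls.}

Assume in addition that $F(t,0)=0$ identically and that $M\ge3\lambda+1$. Put $P=F(0,Y)$. For a formal root $\alpha$, let $h_\alpha=\alpha-\alpha(0)$ be its displacement. For $y\in\Z_p$, let $J(y)$ be the set of formal roots $\alpha$ such that $\alpha(0)$ is optimising for $y$, and set
\[h_y=\frac1{|J(y)|}\sum_{\alpha\in J(y)}h_\alpha .\]
The set $J(y)$ is Galois stable, so $h_y\in\Q_p[[t]]$. This series converges on $\D(M-2\lambda)$ and vanishes at $0$.

\begin{prop}\label{isom}
\begin{enumerate}
\item For $y\in\Z_p$, $t\in\D(M-3\lambda)$ and any formal root $\alpha$ with $\alpha(0)\ne y$,
\[v\big(h_y(t)-h_\alpha(t)\big)>v(y-\alpha(0)).\]
If $\alpha(0)=y$, then $h_y=h_\alpha$.
\item For $t\in\Z_p^q$, the map $H_t(y)=y+h_y(t)$ is a bijective isometry of $\Z_p$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha\ne\beta$ be formal roots. By Proposition \ref{conv} and (F2), the series $\beta-\alpha$ converges and has no zero on $\D(M-2\lambda)$. For $t\in\D(M-3\lambda)$, Lemma \ref{schwarz} gives
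\[v\big(h_\beta(t)-h_\alpha(t)\big)>v\big(\beta(0)-\alpha(0)\big)+\lambda .\]
If $\beta\in J(y)$, then $v(\beta(0)-\alpha(0))\ge v(y-\alpha(0))$. Summing over $\beta\in J(y)$ and dividing by $|J(y)|$, which has valuation at most $\lambda$, proves the inequality. If $\alpha(0)=y$, then $J(y)=\{\alpha\}$.

For the second point, take $y\ne y'$ in $\Z_p$. We claim that $v(h_y(t)-h_{y'}(t))>v(y-y')$. If $v(y-y')>\delta(y)$, then $J(y)=J(y')$ by \eqref{stable} and the difference is zero. Otherwise choose $\alpha\in J(y)$. Both $v(y-\alpha(0))$ and $v(y'-\alpha(0))$ are at least $v(y-y')$, and the claim follows by applying the first point to $y$ and to $y'$.

Thus $H_t:\Z_p\to\Q_p$ preserves distances. The zero series is a formal root, so $H_t(0)=0$ and $H_t(\Z_p)\subseteq\Z_p$. Finally $H_t$ induces an injection, hence a bijection, of each $\Z/p^r\Z$, and so is bijective.
\end{proof}

\section{Cylindrical Decomposition}

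We return to the system \eqref{sys}, from which we discard any zero polynomial. Let $S\subseteq\Z_p^n$ be its set of solutions. It is a union of cosets of $p^k\Z_p^n$.

\subsection{Projections and boxes.}

Define $F_i\in\Z[x_1,\ldots,x_i]$, for $i=n,\ldots,1$, by
\begin{align*}
F_n&=\text{squarefree part of }\ x_nf_1\cdots f_s,\\
F_{i-1}&=\text{squarefree part of }\ x_{i-1}\,\mathrm{Res}_{x_i}\!\left(F_i,\partial F_i/\partial x_i\right)\qquad(i\ge2),
\end{align*}
and put $F_0=1$. The resultant is non-zero, and up to sign it is the leading coefficient of $F_i$ in $x_i$ times the discriminant. Hence:
\begin{itemize}[noitemsep]
\item[(P1)] if $a\in\C_p^{i-1}$ and $F_{i-1}(a)\ne0$, then $F_i(a,Y)$ has $\deg_{x_i}F_i$ distinct roots, one of which is $0$;
\item[(P2)] every zero of one of the $f_\nu$ is a zero of $F_n$.
\end{itemize}
Since $\deg F_{i-1}\le2(\deg F_i)^2$, all the total degrees are at most $D=(2sd+2)^{2^{n-1}}$. For fixed $n$, the $F_i$ are computed in polynomial time. We set
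\[\lambda=\lfloor\log_pD\rfloor,\qquad M_i=1+3\lambda(n-i),\]
so that $M_{i-1}=M_i+3\lambda$ and $p^{M_i}\le pD^{3n}$.

\begin{defn}
A \emph{box of dimension $i$} is a tuple of series $\Psi=(\psi_1,\ldots,\psi_i)$ of the form
\[\psi_l=c_l(t_1,\ldots,t_{l-1})+p^{r_l}t_l,\qquad c_l\in\Q_p[[t_1,\ldots,t_{l-1}]],\quad r_l\in\Z_{\ge0},\]
such that $\Psi$ converges on $\D(M_i)$, the series $F_i\circ\Psi$ has no zero on $\D(M_i)$, and $\Psi(\Z_p^i)\subseteq\Z_p^i$. Its \emph{centre} is $\Psi(0)$ and its \emph{support} is $|\Psi|=\Psi(\Z_p^i)$.
\end{defn}

The map $\Psi$ is injective, and by Fubini's theorem $|\Psi|$ has measure $p^{-r_1-\ldots-r_i}$. There is a single box of dimension $0$, whose support is a point.

\begin{thm}\label{cad}
For every integer $R\ge0$ there is a rooted tree of depth at most $n$, whose vertices of depth $i$ are boxes of dimension $i$, with the following properties.
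\begin{enumerate}
\item A vertex $\Psi$ of depth less than $n$ has at most $(R+1)pD^{3n+1}$ children. Their supports are disjoint and each of them projects onto $|\Psi|$. For every $x\in|\Psi|$, they cover $\{x\}\times\Z_p$ up to a set of measure at most $Dp^{-R-1}$.
\item Each function $v(f_\nu)$ is constant on the support of each vertex of depth $n$.
\item The centres have integer coordinates. For fixed $n$, the tree, the centres and the measures of the supports can be computed in time polynomial in $R$, $p$ and the size of the $f_\nu$.
\end{enumerate}
\end{thm}

We prove this in three steps.

\subsection{Step 1.}

We first extend a box by one dimension. Let $\Psi$ be a box of dimension $i-1$ with centre $a$. By (P1), the polynomial $F(t,Y)=F_i(\Psi(t),Y)$ satisfies all the assumptions of Section \ref{families}, with $M=M_{i-1}$. We use the notation $h_y$ and $H_t$ introduced there.

\begin{lm}\label{lift}
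Let $b+p^r\Z_p$ be a Whitney ball of $F_i(a,Y)$ with margin $M_i$. Then
\[\Psi_b(t,t_i)=\big(\Psi(t),\ b+h_b(t)+p^rt_i\big)\]
is a box of dimension $i$ with centre $(a,b)$. For $t\in\Z_p^{i-1}$, the fibre of its support over $\Psi(t)$ is $H_t(b+p^r\Z_p)$.
\end{lm}

\begin{proof}
Let $\psi_i$ be the last coordinate. It converges on $\D(M_i)$. For $(t,t_i)\in\D(M_i)$ and any formal root $\alpha$, write
\[\psi_i(t,t_i)-\alpha(t)=\big(b-\alpha(0)\big)+\big(h_b(t)-h_\alpha(t)\big)+p^rt_i .\]
The second term has larger valuation than the first, by Proposition \ref{isom}. So has the third, because $v(p^rt_i)>r-M_i\ge\delta(b)$. The sum is therefore non-zero, and $F_i\circ\Psi_b$ has no zero on $\D(M_i)$. The fibre over $\Psi(t)$ is $H_t(b)+p^r\Z_p$. This equals $H_t(b+p^r\Z_p)\subseteq\Z_p$, since $H_t$ is a bijective isometry.
\end{proof}

\subsection{Step 2.}

We build the tree, starting from the box of dimension $0$. The children of $\Psi$ are the boxes $\Psi_b$ attached to the Whitney balls $b+p^r\Z_p$ of $F_i(a,Y)$ on which $\delta\le R$. We choose each representative $b$ to be the integer with $0\le b<p^r$.

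Over the centre $a$, property 1 is Proposition \ref{whitney}. Over any other point $\Psi(t)$, the fibres are obtained by applying the bijection $H_t$, which preserves the measure. Hence property 1 holds everywhere.

If $\Psi$ has dimension $n$, then by (P2) no $f_\nu\circ\Psi$ vanishes on $\D(1)\supseteq\Z_p^n$. Property 2 follows from Lemma \ref{schwarz}.

\subsection{Step 3.}

The series $c_l$ never have to be computed. The centres $(a,b)$ and the exponents $r$ of the children of $\Psi$ depend only on the integer polynomial $F_i(a,Y)$, and the coordinates of $a$ are less than $p^{R+M_1}$. We list the skeletal balls of this polynomial up to level $R+1$ by Lemma \ref{skel}, and read off the Whitney balls as in the proof of Proposition \ref{whitney}. There are at most $\big((R+1)pD^{3n+1}\big)^i$ vertices of depth $i$. This proves property 3, and Theorem \ref{cad}.\qed

\subsection{Application to counting.}

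From now on we take $R=nk+\lceil\log_p(nD)\rceil$. The supports of the vertices of depth $n$ are then disjoint, and they cover $\Z_p^n$ up to a set of measure at most $nDp^{-R-1}\le p^{-nk-1}$.

\begin{corr}\label{count}
For fixed $n$, one can count the solutions of \eqref{sys} modulo $p^k$, and find one if there is any, in deterministic time polynomial in $d$, $s$, $k$ and $p$.
\end{corr}

\begin{proof}
By property 2, the support of a vertex of depth $n$ lies in $S$ if its centre does, and is disjoint from $S$ otherwise. Let $\sigma$ be the total measure of those whose centre is in $S$. The number of solutions is the integer $p^{nk}\,\mathrm{meas}(S)$, and
\[0\le p^{nk}\,\mathrm{meas}(S)-p^{nk}\sigma\le1/p .\]
It therefore equals $\lceil p^{nk}\sigma\rceil$. If it is positive then $\sigma>0$, and one of the centres is a solution.
\end{proof}

\begin{rke}
Prescribing the $j$ lowest digits of $x_i$ amounts to adding a congruence $p^{k-j}(x_i-b)\equiv0$. Order the solutions lexicographically by their digits, lowest digits first. By repeated counting, one can then compute the solution of any given rank in this order, within the same time bound. This gives polynomial time access to all the solutions, although there may be exponentially many.
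\end{rke}

\subsection{Application to quantified sentences.}

\begin{corr}\label{sentence}
Let $\Phi$ be a Boolean formula in the congruences $f_\nu\equiv0\pmod{p^k}$, and let $Q_1,\ldots,Q_n$ be quantifiers over $\Z/p^k\Z$. For fixed $n$, the sentence $Q_1x_1\ldots Q_nx_n\,\Phi$ can be decided in deterministic time polynomial in $d$, $s$, $k$, $p$ and the length of $\Phi$.
\end{corr}

\begin{proof}
Let $T_i$ be the truth value of $Q_{i+1}x_{i+1}\ldots Q_nx_n\,\Phi$, seen as a function on $\Z_p^i$. It is constant on cosets of $p^k\Z_p^i$. We show by descending induction that it is constant on the support of each vertex of depth $i$. For $i=n$ this is property 2.

Let $\Psi$ have depth $i-1$ and let $x\in|\Psi|$. Since $Dp^{-R-1}<p^{-k}$, every coset of $p^k\Z_p$ in the fibre over $x$ meets the support of a child, and every child meets this fibre. So the values of $T_i(x,\cdot)$ are exactly the values of $T_i$ at the centres of the children. They do not depend on $x$, which completes the induction. The sentence is evaluated by climbing the tree.
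\end{proof}

Corollaries \ref{count} and \ref{sentence} make up the second part of the main theorem.

\section{Large Primes}

It remains to prove the first part. We set
\[N=D^n,\qquad L=2N^2+nN+1.\]
If $p\le(4NL)^2$, then $p$ is polynomially bounded and Corollary \ref{count} applies. We therefore assume that
\[p>(4NL)^2 .\]
In particular $p>N\ge D$, so that $\lambda=0$.

Let $S_i\subseteq\Z_p^i$ be the projection of $S$. A point $(a_1,\ldots,a_i)$ is \emph{good} if it lies in $S_i$ and $F_l(a_1,\ldots,a_l)\ne0$ for all $l\le i$. The empty tuple is good exactly when $S\ne\emptyset$. We write $\delta(a_l)$ for the $\delta$ invariant of $a_l$ with respect to $F_l(a_1,\ldots,a_{l-1},Y)$.

\begin{lm}\label{extend}
A good point $(a_1,\ldots,a_{i-1})$ extends to a good point $(a_1,\ldots,a_n)$ with $\delta(a_l)\le k$ for all $l\ge i$.
\end{lm}

\begin{proof}
The fibre of $S_i$ over the given point contains a coset of $p^k\Z_p$, hence $p$ cosets of $p^{k+1}\Z_p$. At most $D<p$ of these are skeletal. Choose $a_i$ in another one, and repeat.
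\end{proof}

\subsection{An arc of solutions.}

The centres $b+h_b(t)$ used so far are algebraic functions, but their degree may be exponential. For large $p$ we can replace the average of the optimising roots by a root of a derivative.

\begin{prop}\label{arc}
Let $a\in\Z_p^n$ be good, let $1\le i\le n$ and put $j=\lceil\delta(a_i)\rceil$. There is $\xi\in\Z_p[[z]]^n$ with $\xi(0)=a$ such that:
\begin{enumerate}[noitemsep]
\item $\xi_l=a_l$ for $l<i$, and $\xi_i=a_i+p^jz$;
\item $f_\nu(\xi)\in p^k\Z_p[[z]]$ for all $\nu$;
\item $\xi$ is a generic point of an irreducible curve of degree at most $N$ in $\mathbb A^n_{\Q_p}$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct $\xi_l\in\Z_p[[z]]$ by induction on $l\ge i$, in such a way that $F_l(\xi_1,\ldots,\xi_l)$ has no zero on $\D(0)=\{v(z)>0\}$. For $l=i$ this holds because $j\ge\delta(a_i)$.

Let $l>i$ and put $F(z,Y)=F_l(\xi_1,\ldots,\xi_{l-1},Y)$. By (P1) and Proposition \ref{conv}, its formal roots converge on $\D(0)$. Their coefficients lie in a finite extension of $\Q_p$, whose ring of integers we denote by $\Or$. Choose a formal root $\alpha_1$ such that $\alpha_1(0)$ is optimising for $a_l$, and put
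\[\pi=a_l-\alpha_1(0),\qquad y=\alpha_1+\pi .\]
For any formal root $\alpha$, Lemma \ref{schwarz} gives $h_{\alpha_1}-h_\alpha\in(\alpha_1(0)-\alpha(0))\,z\Or[[z]]$. Since $v(\alpha_1(0)-\alpha(0))\ge v(a_l-\alpha(0))$, we get
\begin{equation}\label{unit}
y-\alpha\in\big(a_l-\alpha(0)\big)\big(1+z\Or[[z]]\big).
\end{equation}
Thus $u_\alpha=\pi/(y-\alpha)$ lies in the complete local ring $\Or[[z]]$. It is a unit exactly when $\alpha(0)$ is optimising. Let $\kappa\ge1$ be the number of optimising roots, and write
\[F(z,y+\pi Z)=F(z,y)\,Q(Z),\qquad Q(Z)=\prod_\alpha(1+u_\alpha Z).\]
The reduction of $Q$ modulo the maximal ideal has degree $\kappa<p$, so that of $\partial_{\kappa-1}Q$ has degree exactly $1$. By Hensel's lemma, $\partial_{\kappa-1}Q$ has a root $Z_0\in\Or[[z]]$.

Let $G_l=\partial_{\kappa-1}F_l$, the derivative being taken in $x_l$. Then $\beta=y+\pi Z_0$ is a root of $G_l(\xi_1,\ldots,\xi_{l-1},Y)$. Again because the reduction has degree $1$, the constant term $\beta(0)$ is a simple root of $G_l(a_1,\ldots,a_{l-1},Y)$, and it is the only root in the ball $B(a_l,\delta(a_l))$. This ball is Galois stable. Hence $\beta(0)\in\Q_p$, and $\beta\in\Q_p[[z]]$ by the implicit function theorem. We set
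\[\xi_l=\beta-\beta(0)+a_l=y+\pi\big(Z_0-Z_0(0)\big).\]
As $v(\pi)\ge v(a_l-\alpha(0))$ for every $\alpha$, relation \eqref{unit} still holds with $\xi_l$ in place of $y$. So $F_l(\xi_1,\ldots,\xi_l)$ has no zero on $\D(0)$. Taking $\alpha=0$ shows that $\xi_l\in\Z_p[[z]]$. This completes the induction.

By (P2), the series $f_\nu(\xi)$ has no zero on $\D(0)$. By Lemma \ref{schwarz}, its coefficients have valuation at least $v(f_\nu(a))\ge k$. This is the second assertion.

Finally, $\xi$ satisfies $n-1$ equations of degree at most $D$ over $\Q_p$. They are $x_l=a_l$ for $l<i$, and $G_l(x_1,\ldots,x_{l-1},x_l+\gamma_l)=0$ for $l>i$, where $\gamma_l=\beta(0)-a_l$ is the constant found at step $l$. Their Jacobian matrix with respect to the $x_l$, $l\ne i$, is triangular and invertible at $a$. So $a$ lies on a single component of their zero set, which is a curve, of degree at most $N$ by B\'ezout's inequality. This curve contains $\xi$, and $\xi$ is generic on it because $\xi_i$ is not constant.
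\end{proof}

\subsection{Spreading the arc.}

We recall Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA} in the case we need. Let $X$ be a smooth connected $\Z_p$-scheme, and let $X'$ be its normalisation in a finite extension of its function field. Suppose that $X'\to X$ is \'etale away from the divisor $p=0$, and tamely ramified at the generic points of this divisor. Then, \'etale locally on $X$, the scheme $X'$ is a disjoint union of covers of the form $T^e=p$. In particular, the components of the special fibre of $X'$ are disjoint, and $X'\to X$ is \'etale along those of multiplicity one.

\begin{prop}\label{dense}
In the setting of Proposition \ref{arc}, there are at least $p/(2N)$ residues $u\in\F_p$ such that
\[(a_1,\ldots,a_{i-1},a_i+p^jz_0)\in S_i\quad\text{for every $z_0\in\Z_p$ with residue $u$.}\]
\end{prop}

\begin{proof}
Let $K=\Q_p(\xi_1,\ldots,\xi_n)$, a subfield of the fraction field of $\Z_p[[z]]$ containing $z$. If $\eta$ is a $\Q_p$-linear combination of the $\xi_l$, projecting the curve to a plane gives an irreducible relation $P_\eta(z,\eta)=0$ of total degree at most $N$. Choose $\eta$ to be a primitive element of $K/\Q_p(z)$. Then $[K:\Q_p(z)]\le N<p$.

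Let $\Delta(z)$ be the product of $\mathrm{Res}_Y(P_\eta,\partial P_\eta/\partial Y)$ and of the leading coefficients in $Y$ of the $P_{\xi_l}$. Its degree is less than $L$. We scale it so that it lies in $\Z_p[z]$ and is non-zero modulo $p$. Put $X=\operatorname{Spec}\Z_p[z,1/\Delta]$ and let $X'$ be its normalisation in $K$. Away from $p=0$, the finite map $X'\to X$ is \'etale and the $\xi_l$ are regular on $X'$. Its degree is less than $p$, so it is tamely ramified along $p=0$, and Abhyankar's lemma applies.

The local ring $\Z_p[[z]]_{(p)}$ is a discrete valuation ring with uniformiser $p$ and residue field $\F_p((z))$. Its valuation restricts to a valuation $w$ of $K$, which defines a component $U$ of the special fibre of $X'$. This component has multiplicity one, so $X'\to X$ is \'etale along $U$. Its function field embeds in $\F_p((z))$, so $U$ is geometrically irreducible.

The curve $U$ is thus a finite \'etale cover, of degree at most $N<p$, of the projective line minus at most $L$ geometric points. Its smooth completion has at most $NL$ further points, and by the tame Riemann--Hurwitz formula its genus $g$ satisfies $2g\le NL$. Weil's bound gives
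\[|U(\F_p)|\ge p-NL\sqrt p-NL\ge p/2 .\]
These points lie over at least $p/(2N)$ values $u\in\F_p$ of $z$.

The functions $\xi_l$ and $p^{-k}f_\nu(\xi)$ are regular away from $p=0$, and they have $w\ge0$ by Proposition \ref{arc}. Since $X'$ is normal and $U$ meets no other component, they are regular at every point of $U$. Take a point of $U(\F_p)$ over $u$ and any $z_0\in\Z_p$ with residue $u$. By Hensel's lemma, the point lifts to a point of $X'(\Z_p)$ over $z_0$. Evaluating $\xi$ there gives an element of $S$ whose first $i$ coordinates are the required ones.
\end{proof}

\subsection{A random descent.}

We can now prove the first part of the main theorem.

\begin{thm}\label{find}
For fixed $n$, there is a randomised algorithm which runs in expected time polynomial in $d$, $s$, $k$ and $\log p$, never outputs a false solution of \eqref{sys}, and finds a solution with probability at least $1/2$ if there is one.
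\end{thm}

\begin{proof}
A \emph{trial} chooses integers $a_1,\ldots,a_n$ in turn. Given $a_1,\ldots,a_{i-1}$, it proceeds as follows.
\begin{enumerate}[noitemsep]
\item If $F_{i-1}(a_1,\ldots,a_{i-1})=0$, abandon the trial.
\item List the skeletal balls of level at most $k$ of $F_i(a_1,\ldots,a_{i-1},Y)$. There are at most $(k+1)D$ of them.
\item Choose one of them uniformly, say $b+p^j\Z_p$ with $0\le b<p^j$. Choose $u\in\{0,\ldots,p-1\}$ uniformly and put $a_i=b+p^ju$.
\end{enumerate}
At the end it checks whether $(a_1,\ldots,a_n)$ is a solution. By Lemma \ref{skel}, a trial takes expected polynomial time.

Suppose that $(a_1,\ldots,a_{i-1})$ is good. By Lemma \ref{extend}, it extends to a good point $a'\in\Z_p^n$ with $j=\lceil\delta(a_i')\rceil\le k$. The ball $a'_i+p^j\Z_p$ is skeletal, so it is chosen with probability at least $1/((k+1)D)$. If it is chosen, then by Proposition \ref{dense} at least $p/(2N)$ values of $u$ give a point of $S_i$. At most $D\le p/(4N)$ of them give a zero of $F_i$. Hence $(a_1,\ldots,a_i)$ is good with probability at least
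\[\varepsilon=\frac1{4N(k+1)D}.\]
If $S\ne\emptyset$, a trial therefore succeeds with probability at least $\varepsilon^n$. We perform $\varepsilon^{-n}$ independent trials, which is a polynomial number.
\end{proof}

\subsection{Application to $p$-adic points and to factors.}

The two statements below hold for every prime $p$.

\begin{corr}\label{hilbert}
Fix $n$. Given $p$ and integer polynomials in $n$ variables, one can decide whether they have a common zero in $\Z_p^n$ in randomised time polynomial in their size and $\log p$, or in deterministic time polynomial in their size and $p$. The same holds for the existence of a $\Q_p$-point on a closed subvariety of $\mathbb P^n_\Q$ given by homogeneous equations.
\end{corr}

\begin{proof}
We may discard linearly dependent equations. Let $d\ge2$ bound the degrees and let $\ell$ bound the bit lengths of the coefficients. We use a theorem of Birch and McCann \cite{BM}, in the sharper form due to Chistov \cite{Ch}. It provides a positive integer $\Theta$ with $\log_2\Theta<\ell(nd)^{c2^nn^3}$, where $c$ is an absolute constant, such that for every $p$ the system has a solution in $\Z_p$ if and only if it has one modulo $p^{v(\Theta)+1}$. It suffices to apply Theorem \ref{find} or Corollary \ref{count} with any $k$ larger than this bound on $\log_2\Theta$. A projective variety has a $\Q_p$-point if and only if one of its $n+1$ standard affine charts has a $\Z_p$-point.
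\end{proof}

The following was obtained in \cite{CDS} for bounded $k$.

\begin{corr}\label{factor}
Fix $r$. Given a monic $f\in(\Z/p^k\Z)[x]$, a monic factor of degree $r$ can be found, if there is one, in randomised time polynomial in $\deg f$, $k$ and $\log p$. Such factors can be counted in deterministic time polynomial in $\deg f$, $k$ and $p$.
\end{corr}

\begin{proof}
Divide $f$ by $x^r+y_1x^{r-1}+\ldots+y_r$. The $r$ coefficients of the remainder are polynomials of degree at most $\deg f$ in $y_1,\ldots,y_r$, and the factors are their common zeros.
\end{proof}

Two questions are left open. Corollary \ref{count} gives any number of terms of Igusa's Poincar\'e series, but we have not bounded the degree of this rational function, which would be needed to recover it in polynomial time. The method also fails for $\F_p[T]/(T^k)$ when $p$ is small, a case included in the question of \cite{DMS}. In characteristic $p$, the equation $Y^p-Y=t$ has distinct roots for all $t$, while its formal roots converge only for $v(t)>0$, so Proposition \ref{conv} has no analogue there.

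\end{document}
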